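\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\hc}{HSC}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dd}{\,\mathrm{d}}
\let\epsilon=\varepsilon

\begin{document}

\title[Negatively curved metrics and random hypersurfaces]{On the non-existence of negatively curved metrics \\ on random complex hypersurfaces}
\author{Claude}
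\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n$ large and $d\leq \exp(n^{1/4})$, we prove that with probability at least $1-e^{-cn^2}$, a random degree $d$ hypersurface of $\CP^n$ carries no Hermitian metric of non-positive holomorphic sectional curvature. For $n$ large and $d$ arbitrary, we find a non-empty open set of smooth degree $d$ hypersurfaces which carry no K\"ahler metric of negative holomorphic sectional curvature. Thus, in large dimension, there is no degree in which the general hypersurface is a negatively curved K\"ahler manifold, although it is Kobayashi hyperbolic in all high degrees.
\end{abstract}

\maketitle

\section{Introduction}
Let $(Z,h)$ be a compact Hermitian manifold, with Chern connection $\nabla$ and curvature $R^h$. The \emph{holomorphic sectional curvature} of $h$ along a non-zero vector $v\in T^{1,0}Z$ is
$$\hc_h(v)=\frac{R^h(v,\bar v,v,\bar v)}{|v|_h^4}.$$
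We will use it through the following identity, valid for any immersed holomorphic disc $t\mapsto\gamma(t)$ in $Z$:
\begin{equation}\label{bochner}
\partial_t\partial_{\bar t}|\gamma'|_h^2=|\nabla_t\gamma'|_h^2-\hc_h(\gamma')\,|\gamma'|_h^4 .
\end{equation}
This curvature does not increase when $h$ is restricted to a complex submanifold. If it is negative, then $Z$ is Kobayashi hyperbolic~\cite{kobayashi}. The converse fails: Demailly~\cite[\S 8]{demailly} built hyperbolic surfaces in which a very singular curve forbids negative curvature. We refer to~\cite{diverio} for an exposition, and to Broder and Gaussier~\cite{BG} for the Chern slopes of hyperbolic surfaces with or without such metrics.

Kobayashi conjectured that a general hypersurface of high degree in $\CP^n$ is hyperbolic. This is a theorem of Siu~\cite{siu} and Brotbek~\cite{brotbek}. B\'erczi and Kirwan~\cite{BK} showed that it holds in every degree $d\geq P(n)$, where $P$ is a polynomial, and the recent preprint~\cite{KHC} obtains the hyperbolicity of almost every hypersurface of degree $d\geq 2n-2$ in the dimensions that concern us. These results leave aside the metric form of the conjecture:
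\begin{quote}
\emph{Does a general hypersurface of high degree in $\CP^n$ carry a K\"ahler metric, or at least a Hermitian metric, of negative holomorphic sectional curvature?}
\end{quote}
For $n=2$ the answer is yes, by uniformization. To our knowledge, the question was open for every $n\geq3$. We show that for $n$ large the answer is no for K\"ahler metrics in every degree, and no for Hermitian metrics in every degree up to $\exp(n^{1/4})$.

\subsection{Probabilistic setting}
We endow the homogeneous polynomials of degree $j$ on $\C^m$ with the Hermitian norm for which the monomials $\sqrt{j!/\alpha!}\,z^\alpha$ are orthonormal. Equivalently,
\begin{equation}\label{norm}
\|Q\|^2=\binom{m-1+j}{j}\int_{|v|=1}|Q(v)|^2\dd v,
\end{equation}
where $\mathrm{d}v$ always stands for the uniform probability measure on a sphere. A \emph{Kostlan polynomial} is a combination of these monomials whose coefficients are independent complex Gaussians of density $\pi^{-1}e^{-|z|^2}$. Its covariance is $\E[Q(v)\overline{Q(w)}]=\langle v,w\rangle^j$.

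We write $\mu_d$ for the law of a Kostlan polynomial $s$ of degree $d$ on $\C^{n+1}$, and $Z(s)\subset\CP^n$ for its zero locus, which is almost surely smooth. A unit vector $x\in\C^{n+1}$ identifies $T_{[x]}\CP^n$ with $x^\perp$. We normalize the Fubini--Study metric so that this identification is an isometry. Its holomorphic sectional curvature is then $2$. Throughout the paper, $c$ and $C$ denote positive absolute constants, whose values may vary.

\subsection{Statement of the main results}
For a smooth hypersurface $Z\subset\CP^n$, set
$$K(Z):=\inf_h\ \max\left\{\hc_h(v)\,|v|_h^2,\ v\in T^{1,0}Z,\ |v|_{\mathrm{FS}}=1\right\},$$
where $h$ runs over all smooth Hermitian metrics on $Z$. The factor $|v|^2_h$ makes the maximum invariant under rescaling of $h$. The induced metric shows that $K(Z)\leq2$. If $Z$ has a metric with $\hc_h\leq0$, then $K(Z)\leq0$.

\begin{theorem}\label{theorem1}
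There exist $c>0$ and $n_0$ such that for any $n\geq n_0$ and any $1\leq d\leq\exp(n^{1/4})$,
$$\mu_d\left[K(Z(s))\geq2-\frac1d\right]\geq1-e^{-cn^2}.$$
In particular, with at least this probability, every Hermitian metric on $Z(s)$ has positive holomorphic sectional curvature in some direction.
\end{theorem}

Hence no metric does appreciably better than the induced one. A hypersurface which contains a line satisfies $K(Z)=2$, but for $d\geq2n-2$ a random hypersurface almost surely contains no line.

For K\"ahler metrics, our second theorem needs no bound on the degree.

\begin{theorem}\label{theorem2}
There exists $n_0$ such that for any $n\geq n_0$ and any $d\geq1$, there is a non-empty set of degree $d$ polynomials $s$, open for the usual topology, for which $Z(s)\subset \CP^n$ is smooth and carries no K\"ahler metric of negative holomorphic sectional curvature.
\end{theorem}

Such a set has positive measure. The K\"ahler question above therefore has a negative answer, whether ``general'' means Zariski general, very general or almost every.

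\begin{corollary}[Hyperbolic hypersurfaces]\label{coro}
Let $n$ be large enough and $d\geq P(n)$.
\begin{enumerate}
\item (Hermitian metrics) If $d\leq\exp(n^{1/4})$, then with probability at least $1-e^{-cn^2}$, $Z(s)$ is hyperbolic and has no Hermitian metric with $\hc\leq0$.
\item (K\"ahler metrics) There is a non-empty open set of smooth degree $d$ hypersurfaces which are hyperbolic and have no K\"ahler metric with $\hc<0$.
\end{enumerate}
\end{corollary}

Using~\cite{KHC} instead of~\cite{BK}, one may replace $P(n)$ by $2n-2$. Note that we do not estimate $n_0$, and that our arguments say nothing in small dimension. We also do not decide the Hermitian question for $d>\exp(n^{1/4})$.

The situation is different in high codimension. Mohsen~\cite{mohsen} constructed complete intersections of codimension $r$, with $3r\geq2n$, whose induced metric has negative holomorphic sectional curvature. Ancona and Gayet~\cite{AG} proved that for $2r\geq n$, the induced metric of a random submanifold of large degree has this property on most of the volume. Our starting point is their method: they read the curvature on the second derivative of the equation, view the jet of the equation as a Gaussian tensor, and integrate with the Kac--Rice formula. As they observe, for $2r<n$ the second derivative has isotropic directions at every point, and along them the induced curvature is the ambient one.

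We show that these directions obstruct \emph{all} metrics. For Theorem~\ref{theorem1}, we integrate~\eqref{bochner} against a measure of Kac--Rice type, carried by the lines which have contact of order about $\log d$ with $Z(s)$. Sliding the contact point along the line changes this measure by a term of mean zero. In large dimension, the average of this term over the directions at a point is very small, at all points simultaneously. For Theorem~\ref{theorem2}, we use an exact integral formula on hypersurfaces of complex tori. It is an obstruction as soon as the second derivative is everywhere far from having small rank.

Lines of high contact are a classical tool in algebraic hyperbolicity, see~\cite{pacienza}. Imitating a missing object by a Gaussian conditioning is close in spirit to the pseudo-calibration of~\cite{barak}. Lemma~\ref{fourier} is akin to the regularity results of~\cite{HMP}, and Proposition~\ref{trace} is a variant, on a quadric cone, of Berger's averaging argument (see~\cite{diverio}).

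\section{Symmetric tensors and isotropic vectors}
This section gathers three facts of linear algebra. The first two serve for Theorem~\ref{theorem1}, and the last one for Theorem~\ref{theorem2}.

\begin{lemma}\label{powers}
Let $m\geq16$, $p=\lfloor m/16\rfloor$, and let $v_1,\dots,v_{2p}$ be unit vectors of $\C^m$ with Gram matrix $G$.
\begin{enumerate}
\item For any $j\geq2$,
$\displaystyle\Big\|\sum_{a\leq p}v_a^{\otimes j}-\sum_{a>p}v_a^{\otimes j}\Big\|\geq\frac12(\det G)^{1/p}.$
\item If the $v_a$ are independent and uniform, then $\E[(\det G)^{-m/2}]\leq2^{pm/4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ and $W$ be the matrices with columns $v_a$ and $v_a^{\otimes(j-1)}$ respectively. The tensor in (1) is $VDW^{\mathsf T}$, where $D$ is diagonal with entries $\pm1$. The Gram matrix $G'$ of $W$ is the entrywise product of $G$ with a positive semi-definite matrix with unit diagonal. Hence $\det G'\geq\det G$, by Oppenheim's inequality~\cite[\S 7.8]{HJ}.

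Both $G$ and $G'$ have trace $2p$, so that for each of them the product of the $p$ largest eigenvalues is at most $2^p$. Their $(p+1)$-th largest eigenvalues are thus at least $\lambda:=\frac12(\det G)^{1/p}$, which we may assume positive. Consequently $|Vy|\geq\sqrt\lambda|y|$ on a subspace of $\C^{2p}$ of dimension $p+1$. Another subspace of dimension $p+1$ consists of vectors $y=DW^{\mathsf T}z$ with $|y|\geq\sqrt\lambda|z|$. These two subspaces share a non-zero vector, which proves (1).

For (2), write $\det G$ as the product over $a$ of the squared distances from $v_a$ to the span of $v_1,\dots,v_{a-1}$. For $a\geq 2$ these are independent Beta variables with parameters $(m-a+1,a-1)$. Therefore
$$\E[(\det G)^{-m/2}]=\prod_{a=2}^{2p}\prod_{i=1}^{a-1}\frac{m-i}{m/2-i}\leq4^{2p^2}\leq2^{pm/4}.\qedhere$$
\end{proof}

\begin{lemma}\label{Lp}
For any homogeneous polynomial $Q$ of degree $j\geq1$ on $\C^m$ and any integer $\ell\geq1$,
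$$\Big(\int_{|v|=1}|Q|^{2\ell}\dd v\Big)^{1/2\ell}\leq\Big(\frac{j\ell}{m}\Big)^{j/2}\|Q\|.$$
\end{lemma}
\begin{proof}
The norm~\eqref{norm} is that of symmetric tensors, and symmetrization is an orthogonal projection. Hence $\|Q^\ell\|\leq\|Q\|^\ell$. Now apply~\eqref{norm} to $Q^\ell$, and use $\binom{m-1+j\ell}{j\ell}\geq(m/j\ell)^{j\ell}$.
\end{proof}

A symmetric bilinear form $q$ on $\C^m$ has an operator norm $\|q\|_\op$ and a Hilbert--Schmidt norm $\|q\|_\HS$. It also defines a linear form on $\sym^2\C^m\subset\C^m\otimes\C^m$, whose kernel we denote by $q^\perp$.

\begin{proposition}\label{trace}
There exists $\epsilon_0>0$, independent of $m$, with the following property. Let $q\neq0$ satisfy $\|q\|_\op\leq\epsilon_0\|q\|_\HS$. Let $H$ be a Hermitian form on $\sym^2\C^m$ such that $H(v\otimes v)\geq0$ whenever $q(v,v)=0$. Then $\tr(H_{|q^\perp})\geq0$.
\end{proposition}
\begin{proof}
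After scaling, in a suitable unitary basis $(e_i)$ we have $q(v,v)=\sum\lambda_iv_i^2$, with $0\leq\lambda_i\leq\epsilon_0$ and $\sum\lambda_i^2=1$. Define real symmetric matrices by
$$A_{ij}=\Re H(e_i\otimes e_i,e_j\otimes e_j),\qquad B_{ij}=H\Big(\frac{e_i\otimes e_j+e_j\otimes e_i}{\sqrt2}\Big)\ \ (i\neq j),\qquad B_{ii}=0.$$
Let $\Pi$ be the orthogonal projection of $\mathbb R^m$ onto $\lambda^\perp$. Then
$$\tau:=2\tr(H_{|q^\perp})=2\tr(\Pi A\Pi)+\sum_{i,j}B_{ij}.$$
For $y\in\lambda^\perp$, all the vectors $v=(\pm\sqrt{y_i})_i$ are isotropic. Averaging $H(v\otimes v)$ over the signs gives
\begin{equation}\label{signs}
y^{\mathsf T}Ay+\sum_{i,j}B_{ij}|y_i||y_j|\geq0.
\end{equation}

We apply this to a random $y$. Let $r_i$ be independent variables equal to $\frac14,1,4$ with probabilities $\frac{16}{45},\frac{25}{45},\frac4{45}$, so that $\E r_i=1$ and $\E r_i^2=2$. Let $\sigma_i$ be independent uniform signs, independent of $r$. Put
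$$\zeta_i=\lambda_i\sigma_i,\qquad t=\sum_i\zeta_ir_i,\qquad y=\Pi\big((\sigma_ir_i)_i\big).$$
Then $\E t^4\leq C$ and $|y_i|=|r_i-t\zeta_i|=:r_i+\eta_i$. Moreover $\eta=-t\zeta+\eta'$, where $\eta'_i=2(t\zeta_i-r_i)_+\leq2t^2\lambda_i^2$. In particular $|\eta|\leq|t|$ and $|\eta'|\leq2\epsilon_0t^2$. Set
$$F=\sum_i(\Pi A\Pi)_{ii}r_i^2+r^{\mathsf T}Br,\qquad\Sigma^2=\E|Br|^2=\|B\|_\HS^2+|B\mathbf 1|^2,$$
where $\mathbf 1=(1,\dots,1)$. We have $\E F=\tau$. Averaging~\eqref{signs} over $\sigma$ yields
$$F\geq-\E_\sigma\big[-2t\,\zeta^{\mathsf T}Br+2\eta'^{\mathsf T}Br+t^2\zeta^{\mathsf T}B\zeta+\eta'^{\mathsf T}B(\eta-t\zeta)\big].$$
Now $\E(\zeta^{\mathsf T}Br)^2\leq\epsilon_0^2\Sigma^2$, and $\E(\zeta^{\mathsf T}B\zeta)^2\leq2\epsilon_0^4\Sigma^2$ because $B$ has zero diagonal. By Cauchy--Schwarz, the negative part of $F$ satisfies
\begin{equation}\label{neg}
\E F_-\leq C\epsilon_0\Sigma.
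\end{equation}

On the other hand, we have the orthogonal decomposition
$$F-\tau=\sum_i\big[(\Pi A\Pi)_{ii}(r_i^2-2)+2(B\mathbf 1)_i(r_i-1)\big]+2\sum_{i<j}B_{ij}(r_i-1)(r_j-1).$$
Since $1,r_i,r_i^2$ are linearly independent, $\|F-\tau\|_{L^2}\geq c\Sigma$. A sum of functions of at most two of the $r_i$ satisfies $\|\cdot\|_{L^4}\leq C\|\cdot\|_{L^2}$, by hypercontractivity~\cite[Chapter 10]{odonnell}. H\"older's inequality then gives $\|F-\tau\|_{L^1}\geq c\Sigma$.

Assume that $\tau<0$. Then $\E F_-\geq\E(F-\tau)_-=\frac12\|F-\tau\|_{L^1}\geq c\Sigma$. For $\epsilon_0$ small enough, \eqref{neg} forces $\Sigma=0$, and then $F\geq0$. This contradicts $\E F=\tau<0$.
\end{proof}

\section{Two formulas for the holomorphic sectional curvature}
The results of this section are deterministic. They are Proposition~\ref{formula1}, for Hermitian metrics on projective hypersurfaces, and Proposition~\ref{formula2}, for K\"ahler metrics on hypersurfaces of tori.

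\subsection{Osculating lines}
Let $\mathcal S$ be the manifold of orthonormal pairs $(x,v)$ in $\C^{n+1}$, with its invariant probability measure $\vol$. For $t\in\C$, let
$$x_t=\frac{x+tv}{\sqrt{1+|t|^2}},\qquad v_t=\frac{v-\bar tx}{\sqrt{1+|t|^2}},\qquad\Delta f(x,v)=\partial_t\partial_{\bar t}f(x_t,v_t)_{|t=0}.$$
Then $\Delta=\frac12(X\bar X+\bar XX)$, where $X=v\cdot\partial_x-\bar x\cdot\partial_{\bar v}$. The real and imaginary parts of $X$ come from the action of $U(2)$ on pairs, which preserves $\vol$. Hence $\Delta$ is symmetric.

For a polynomial $s$ of degree $d$, define functions $s_j$ on $\mathcal S$ by
\begin{equation}\label{taylor}
s(x+tv)=\sum_{j=0}^d\binom dj^{1/2}s_j(x,v)\,t^j,
\end{equation}
and $s_j=0$ for the other values of $j$. Assume that $s$ vanishes transversally, and let $h$ be a Hermitian metric on $Z(s)$. We extend $h$ to a smooth Hermitian metric on $\CP^n$ and set $u(x,v)=|v|_h^2$, where $v$ is seen in $T_{[x]}\CP^n$.

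\begin{lemma}\label{pointwise}
At any point of $\mathcal S$ where $s_0=s_1=s_2=0$, the curvature of $(Z(s),h)$ satisfies
$$\hc_h(v)\,u^2\geq2u-\Delta u.$$
\end{lemma}
\begin{proof}
By the implicit function theorem, $Z(s)$ contains a holomorphic disc $\gamma(t)=[x+tv+O(t^3)]$. The number $\partial_t\partial_{\bar t}|\gamma'|_h^2(0)$ depends only on the $2$-jet of $\gamma$, so it can be computed on the line $[x+tv]$. Along this line the squared speed is $u(x_t,v_t)(1+|t|^2)^{-2}$. The number is therefore $\Delta u-2u$, and we conclude by~\eqref{bochner}.
\end{proof}

Fix $2\leq k<d$ and assume that $0$ is a regular value of $J=(s_0,\dots,s_k):\mathcal S\to\C^{k+1}$. For a smooth function $f$ on $\mathcal S$, the measure $J_*(f\vol)$ has a smooth density $D_f(z_0,\dots,z_k)$ near the origin. By the coarea formula, $f\mapsto D_f(0)$ is a non-negative measure carried by $J^{-1}(0)$.

\begin{proposition}\label{formula1}
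With these notations,
$$D_{\Delta u}(0)=(k+1)(d-k)\left(\partial_{z_k}\partial_{\bar z_k}D_{|s_{k+1}|^2u}(0)+D_u(0)\right).$$
\end{proposition}
\begin{proof}
Let $b_j=\sqrt{(j+1)(d-j)}$. Differentiating~\eqref{taylor} and using homogeneity, we get $Xs_j=b_js_{j+1}$ and $\bar Xs_j=-b_{j-1}s_{j-1}$. The derivative of $|J|^2$ telescopes:
$$X|J|^2=b_ks_{k+1}\overline{s_k},\qquad\Delta|J|^2=b_k^2\big(|s_{k+1}|^2-|s_k|^2\big).$$
For $a>0$, let
\begin{equation}\label{delta}
\delta_a(z)=\frac a\pi e^{-a|z|^2},\qquad z\in\C.
\end{equation}
The product $\prod_{j\leq k}\delta_a(s_j)$ is a multiple of $e^{-a|J|^2}$, so that
$$\Delta\prod_{j\leq k}\delta_a(s_j)=b_k^2\prod_{j<k}\delta_a(s_j)\,\Big(|s_{k+1}|^2(\partial_z\partial_{\bar z}\delta_a)(s_k)+a|s_k|^2\delta_a(s_k)\Big).$$
Multiply by $u$, integrate, use the symmetry of $\Delta$, and let $a\to\infty$. Both $\delta_a$ and $a|z|^2\delta_a$ tend to the Dirac mass at $0$, and the result follows.
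\end{proof}

\subsection{Hypersurfaces of a complex torus}
Let $Y$ be a smooth compact hypersurface, of dimension $m\geq2$, in a flat complex torus. Near $x\in Y$, choose unitary affine coordinates in which $Y$ is a graph
$$z_{m+1}=f(z)=\tfrac12q_x(z,z)+O(|z|^3),\qquad z\in\C^m.$$
The form $q_x$ is the second fundamental form of $Y$. Let $h$ be any K\"ahler metric on $Y$. In the coordinates $z$, write $h_{i\bar k}=\varphi_{i\bar k}$ for a local potential $\varphi$, and define
$$H_x(S)=\sum_{i,j,k,l}\varphi_{ij\bar k\bar l}(0)\,S_{ij}\overline{S_{kl}},\qquad S\in\C^m\otimes\C^m.$$
This Hermitian form depends only on the symmetric part of $S$. By~\eqref{bochner}, applied to the disc $z=tv$,
\begin{equation}\label{Hpos}
H_x(v\otimes v)\geq-\hc_h(v)|v|_h^4.
\end{equation}

\begin{proposition}\label{formula2}
If $\omega$ denotes the flat K\"ahler form, then
$\displaystyle\int_Y\|q_x\|_\HS^2\tr\big(H_{x|q_x^\perp}\big)\,\omega^m=0.$
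\end{proposition}
\begin{proof}
On the total space $TY$, consider the function $u(x,w)=|w|_h^2$ and the holomorphic map $\pi:TY\to\C^{m+1}$, $(x,w)\mapsto w$. Let $\Omega$ be the standard Gaussian volume form on $\C^{m+1}$. The form $\pi^*\Omega$ is closed and decays rapidly in the fibres. By Stokes' formula,
\begin{equation}\label{stokes}
\int_{TY}i\partial\bar\partial u\wedge\pi^*\Omega\wedge\omega^{m-2}=0.
\end{equation}

Let us integrate over the fibre at $x$. We may assume that $q_x(z,z)=\sum\lambda_jz_j^2$ with $\lambda_j\geq0$. In coordinates, $\pi(z,w)=(w,\mathrm df_z(w))$. At $z=0$, the form $\pi^*\Omega$ is thus a constant multiple of the Gaussian volume form in $w\in\C^m$, times $i\vartheta\wedge\bar\vartheta$, where $\vartheta=\sum\lambda_jw_j\mathrm dz_j$. Only the terms $\mathrm dz_j\wedge\mathrm d\bar z_l$ of $\partial\bar\partial u$ contribute. Up to a positive constant depending on $m$, the fibre integral is $\omega^m$ times the Gaussian mean of
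$$\Big(\sum_l\lambda_l^2|w_l|^2\Big)\sum_jH_x(w\otimes e_j)-H_x\Big(w\otimes\sum_j\lambda_j\overline{w_j}e_j\Big).$$
Put $H_{ij}=\varphi_{ij\bar i\bar j}(0)$. Since $\E[w_iw_l\overline{w_jw_k}]=\delta_{ij}\delta_{lk}+\delta_{ik}\delta_{lj}$, this mean is
$$\sum_{i,j}\big(\|q_x\|_\HS^2+\lambda_i^2-\lambda_j^2\big)H_{ij}-H_x\Big(\sum_j\lambda_je_j\otimes e_j\Big).$$
As $H_{ij}=H_{ji}$, the terms $\lambda_i^2-\lambda_j^2$ cancel. What remains is $\|q_x\|_\HS^2\tr(H_{x|q_x^\perp})$, so that~\eqref{stokes} is the stated formula.
\end{proof}

\section{Jets of random polynomials and of random theta functions}
We now estimate the terms of the two formulas for random equations.

\subsection{Random polynomials}\label{jets}
In this paragraph, $s$ has law $\mu_d$, $n$ is large, and
\begin{equation}\label{range}
n\leq d\leq\exp(n^{1/4}),\qquad k=\lceil\log d\rceil,\qquad m=n-1.
\end{equation}
An event is called \emph{typical} if its probability is at least $1-e^{-cn^2}$.

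Let $\Theta$ be the set of orthonormal triples $\theta=(x,\nu,e)$ in $\C^{n+1}$. For $0<\delta<1$, it has a $\delta$-net with at most $(C/\delta)^{6n+6}$ points. Let $S_\theta$ be the unit sphere of $\{x,\nu\}^\perp\simeq\C^m$. For $v,w\perp x$, the covariance of $s(x+v)$ and $s(x+w)$ is $(1+\langle v,w\rangle)^d$. Hence, for fixed $\theta$, the functions $s_j(x,\cdot)$ on $S_\theta$ are \emph{independent Kostlan polynomials} of degrees $j$.

Two orthonormal pairs or triples at distance $\delta$ differ by a unitary map $U$ with $\|U-\Id\|_\op\leq C\delta$. The constant is absolute, since one can work in a subspace of dimension $6$. We compare integrals over $S_\theta$ and $S_{U\theta}$ through the change of variable $v\mapsto Uv$, which leaves $\langle v,e\rangle$ unchanged.

\begin{lemma}\label{sup}
The following event $\mathcal E$ is typical: all the $s_j$ are bounded by $d^2$ and $d^3$-Lipschitz on $\mathcal S$.
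\end{lemma}
\begin{proof}
Let $M$ be the maximum of $|s|$ on the unit ball. By Cauchy's estimate on discs of radius $1/d$, $s$ is $3dM$-Lipschitz there. Hence $M$ is at most twice the maximum of $|s|$ on a $\frac1{6d}$-net of the sphere, and
$$\mu_d[M>2d]\leq(Cd)^{2n+2}e^{-d^2}\leq e^{-n^2/2}.$$
By~\eqref{norm} on the plane spanned by $x$ and $v$, we have $|s_j|\leq\sqrt{d+1}\,M$. The same bound for the polynomial $s\circ U-s$ shows that $s_j$ is $Cd^{3/2}M$-Lipschitz.
\end{proof}

Consider the following four functions from $S_\theta$ to $[0,1]$:
$$w_0=1,\quad w_1=\big(1-d^{12k}|\langle v,e\rangle|^2\big)_+,\quad w_2=|\langle v,e\rangle|^2,\quad w_3=w_2\min\big(1,d^{-4}|s_{k+1}|^2\big).$$
Let $\rho_{\theta,i}$ be the image of $w_i\dd v$ under $(s_2,\dots,s_k):S_\theta\to\C^{k-1}$. Its Fourier transform is
$$\widehat\rho_{\theta,i}(\xi)=\int_{S_\theta}w_i\exp\Big(2\sqrt{-1}\,\Re\sum_{j=2}^k\overline{\xi_j}s_j\Big)\dd v.$$

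\begin{lemma}\label{fourier}
Typically, $|\widehat\rho_{\theta,i}(\xi)|\leq|\xi|^{-20k}$ for all $\theta\in\Theta$, all $i$ and all $|\xi|\geq d^2$.
\end{lemma}
\begin{proof}
Fix $\theta$, $i$ and $|\xi|\geq d^2$, and let $p=\lfloor m/16\rfloor$. Expand $|\widehat\rho_{\theta,i}(\xi)|^{2p}$ as an integral over $v_1,\dots,v_{2p}\in S_\theta$. The weight $w_i$ is independent of $s_2,\dots,s_k$. Moreover, the variables $\sum_{a\leq p}s_j(x,v_a)-\sum_{a>p}s_j(x,v_a)$ are independent complex Gaussians, whose standard deviations are the norms in Lemma~\ref{powers}(1). Using this lemma and the inequality $e^{-y}\leq(r/y)^r$ with $r=pm/4$, we obtain
\begin{equation}\label{moment}
\E|\widehat\rho_{\theta,i}(\xi)|^{2p}\leq\E\exp\Big(-\frac{|\xi|^2}4(\det G)^{2/p}\Big)\leq\Big(\frac{2pm}{|\xi|^2}\Big)^{pm/4}\leq|\xi|^{-pm/4}.
\end{equation}

Let $N=20k$ and $t=2^ld^2$, with $l\geq0$ an integer. The set $\Theta\times\{t\leq|\xi|\leq2t\}$ has a $t^{-3N}$-net with at most $t^{CNn}$ points. By~\eqref{moment}, the probability that some $|\widehat\rho_{\theta,i}(\xi)|$ exceeds $t^{-2N}$ on this net is at most
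$$t^{CNn+4Np-pm/4}\leq t^{-cn^2},$$
since $N=O(n^{1/4})$. The sum of these probabilities over $l$ is at most $e^{-cn^2}$.

On $\mathcal E$, the function $(\theta,\xi)\mapsto\widehat\rho_{\theta,i}(\xi)$ is $d^5t$-Lipschitz on the above set. The bound on the net thus gives $|\widehat\rho_{\theta,i}(\xi)|\leq2t^{-2N}\leq|\xi|^{-N}$ on the whole set.
\end{proof}

We write $\mathrm d\xi$ for $\pi^{-2(k-1)}$ times the Lebesgue measure of $\C^{k-1}$, so that Fourier inversion holds without constant. In polar coordinates,
\begin{equation}\label{tails}
\int_{|\xi|\leq d^2}\mathrm d\xi\leq d^{4k-4},\qquad\int_{|\xi|\geq d^2}|\xi|^{2-20k}\dd\xi\leq d^{-36k}.
\end{equation}
On the event of Lemma~\ref{fourier}, each $\rho_{\theta,i}$ therefore has a $\mathcal C^2$ density, with bounds uniform in $\theta$. We denote this density by the same symbol.

\begin{lemma}\label{lower}
Typically, $\rho_{\theta,2}(0)\geq d^{-20k}$ for all $\theta\in\Theta$.
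\end{lemma}
\begin{proof}
We work on the events of the two previous lemmas. Any $k$-dimensional subspace of $\{x,\nu\}^\perp$ contains a unit vector $v_0$ at which the $k-1$ homogeneous polynomials $s_2,\dots,s_k$ vanish. Let $\tau>0$ be small. In the unit sphere of this subspace, the set where $|\langle v,v_0\rangle|^2\geq1-\tau^2/(2d^6)$ has measure $(\tau^2/2d^6)^{k-1}$. Its points lie within $\tau/d^3$ of a unit multiple of $v_0$, so they satisfy $|s_j|\leq\tau$ for $2\leq j\leq k$. Averaging over the subspaces and letting $\tau\to0$, we get
$$\rho_{\theta,0}(0)\geq(2\pi d^6)^{1-k}\geq d^{-7k}.$$
Next, $|\widehat\rho_{\theta,1}|\leq\int w_1\dd v\leq md^{-12k}$. Fourier inversion and~\eqref{tails} give $\rho_{\theta,1}(0)\leq d^{-8k}$. We conclude with the inequality $w_2\geq d^{-12k}(w_0-w_1)$.
\end{proof}

The next proposition shows that the two terms in Proposition~\ref{formula1} nearly cancel above each point.

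\begin{proposition}\label{cancel}
Typically, for all $\theta\in\Theta$,
$$\big|d^4\,\partial_{z_k}\partial_{\bar z_k}\rho_{\theta,3}(0)+\rho_{\theta,2}(0)\big|\leq d^{-3}\rho_{\theta,2}(0).$$
\end{proposition}
\begin{proof}
Set $a=d^{40k}$ and $\eta=d^{-30k}$. With $\delta_a$ as in~\eqref{delta}, define a positive measure on $S_\theta$ and a real function on $\C$ by
$$\beta_\theta=w_2\prod_{j=2}^{k-1}\delta_a(s_j)\dd v,\qquad\kappa(z)=\frac1{\pi^2}\int_{|\zeta|\leq d^2}e^{2\sqrt{-1}\,\Re(\bar\zeta z)}\dd\mathrm{Leb}(\zeta).$$
We write $|\beta_\theta|$ for the mass of $\beta_\theta$. Let
$$\Psi_+(z,z')=\kappa(z),\qquad\Psi_-(z,z')=\min(|z'|^2,d^4)\,\partial_z\partial_{\bar z}\kappa(z),\qquad I_\pm(\theta)=\int\Psi_\pm(s_k,s_{k+1})\dd\beta_\theta.$$

\emph{Step 1: the two terms are close to $I_\pm$.} The numbers $\rho_{\theta,2}(0)$ and $d^4\partial_{z_k}\partial_{\bar z_k}\rho_{\theta,3}(0)$ are the integrals of $\widehat\rho_{\theta,2}$ and of $-d^4|\xi_k|^2\widehat\rho_{\theta,3}$. One obtains $I_+$ and $I_-$ by inserting in these integrals the factor
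$$\mathbf 1_{\{|\xi_k|\leq d^2\}}\exp\Big(-\frac1a\sum_{j=2}^{k-1}|\xi_j|^2\Big).$$
This factor lies in $[0,1]$, and is at least $1-d^4/a$ when $|\xi|\leq d^2$. By Lemma~\ref{fourier} and~\eqref{tails}, typically, for all $\theta$,
\begin{equation}\label{step1}
|I_+(\theta)-\rho_{\theta,2}(0)|\leq\eta,\qquad|I_-(\theta)-d^4\partial_{z_k}\partial_{\bar z_k}\rho_{\theta,3}(0)|\leq\eta.
\end{equation}

\emph{Step 2: concentration for fixed $\theta$.} The functions $\Psi_\pm$ are bounded by $d^{15}$ and $d^{15}$-Lipschitz. Both $e^{-|\zeta|^2}$ and $|\zeta|^2e^{-|\zeta|^2}$ have integral $\pi$ over $\C$. Hence the means of $\Psi_\pm$ at two independent standard complex Gaussians are $\pm\pi^{-1}+O(e^{-d})$. We condition on the restrictions of $s_2,\dots,s_{k-1}$ to $S_\theta$. This fixes $\beta_\theta$, and the conditional mean of $I_\pm(\theta)$ is $(\pm\pi^{-1}+O(e^{-d}))|\beta_\theta|$.

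The density of $\beta_\theta$ is at most $a^k$. Let $Q$ be homogeneous of degree $j\in\{k,k+1\}$, and let $\ell=k^2$. By H\"older's inequality and Lemma~\ref{Lp},
$$\int|Q|\dd\beta_\theta\leq a^{k/2\ell}\,|\beta_\theta|^{1-1/2\ell}\Big(\frac{j\ell}m\Big)^{j/2}\|Q\|\leq\Big(\frac{a^k}\eta\Big)^{1/2\ell}\Big(\frac{j\ell}m\Big)^{j/2}(|\beta_\theta|+\eta)\|Q\|.$$
Here $(a^k/\eta)^{1/2\ell}\leq d^{21}$. By~\eqref{range}, $j\ell/m\leq Cn^{-1/4}$ and $j\geq\log d$, so that $(j\ell/m)^{j/2}\leq d^{-100}$ for $n$ large. Thus $I_\pm(\theta)$, as a function of the pair of Kostlan polynomials $(s_k,s_{k+1})$, is Lipschitz with constant $d^{-60}(|\beta_\theta|+\eta)$.

A $\Lambda$-Lipschitz function of a standard complex Gaussian vector deviates from its mean by more than $t$ with probability at most $2e^{-t^2/\Lambda^2}$, see~\cite{ledoux}. Therefore, outside an event of probability at most $4\exp(-d^{100})$,
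\begin{equation}\label{step2}
\big|I_\pm(\theta)\mp\pi^{-1}|\beta_\theta|\big|\leq Cd^{-10}(|\beta_\theta|+\eta).
\end{equation}

\emph{Step 3: conclusion.} The set $\Theta$ has a $d^{-100k^2}$-net with at most $\exp(Cnk^3)\leq\exp(Cn^{7/4})$ points. Typically, \eqref{step2} holds on this net. On $\mathcal E$, the functions $I_\pm(\theta)$ and $|\beta_\theta|$ are $d^{50k^2}$-Lipschitz in $\theta$. Hence~\eqref{step2} typically holds for all $\theta$, with a larger $C$.

By Lemma~\ref{lower}, $\eta\leq d^{-10}\rho_{\theta,2}(0)$. The estimates~\eqref{step1} and~\eqref{step2} for $I_+$ then give $|\beta_\theta|\leq C\rho_{\theta,2}(0)$. Adding the estimates for $I_+$ and $I_-$, we bound the left-hand side of the proposition by $Cd^{-10}\rho_{\theta,2}(0)$.
\end{proof}

\subsection{Random theta functions}\label{theta}
For $a\in\C^g$ and an entire function $f$ on $\C^g$, set
$$W_af(z)=f(z+a)\,e^{-\langle z,a\rangle-|a|^2/2}.$$
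These operators are unitary on the Bargmann--Fock space, which has orthonormal basis $z^\alpha/\sqrt{\alpha!}$. They satisfy $W_aW_b=e^{-i\Im\langle a,b\rangle}W_{a+b}$. Hence they define an action of the lattice $\Gamma=\sqrt{2\pi g}\,\Z[i]^g$.

The $\Gamma$-invariant entire functions are the sections of a line bundle $L$ over $A=\C^g/\Gamma$. The torus $A$ is a product of $g$ elliptic curves, and $L$ is the exterior product of line bundles of degree $2g$ on the factors.

\begin{proposition}\label{goodtheta}
For $g$ large enough, some $f\in H^0(A,L)$ vanishes transversally along a hypersurface which satisfies $\|q_x\|_\op<\epsilon_0\|q_x\|_\HS$ at every point $x$.
\end{proposition}
\begin{proof}
Take $f$ to be a standard Gaussian for the $L^2$ product with weight $\pi^{-g}e^{-|z|^2}$ on a fundamental domain. By unfolding the reproducing formula of the Bargmann--Fock space, the covariance of $f$ is the sum over $\gamma\in\Gamma$ of the kernels of the $W_\gamma$. For $x\in\C^g$, the covariance of $W_xf$ is the same sum, with coefficients of modulus one, equal to $1$ for $\gamma=0$.

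The compression of $W_\gamma$ to the polynomials of degree at most $2$ has norm at most $Ce^{-|\gamma|^2/4}$. Indeed, after rotating $\gamma$ onto the first axis, it suffices to bound a $3\times3$ matrix whose entries are polynomials in $|\gamma|$ times $e^{-|\gamma|^2/2}$. Moreover,
$$\sum_{\gamma\neq0}e^{-|\gamma|^2/4}=\Big(\sum_{j\in\Z}e^{-\pi gj^2/2}\Big)^{2g}-1\underset{g\to\infty}{\longrightarrow}0.$$
So for $g$ large, the $2$-jet of $W_xf$ at $0$ has covariance between $\frac12\Id$ and $2\,\Id$ in the above basis. Let $B_x$ be the Hessian of $W_xf$ at $0$. Then $\|B_x\|_\HS^2$ is twice the squared norm of the quadratic part of the jet, which has $g(g+1)/2$ coordinates. Consequently,
$$\mathbb P\big[|W_xf(0)|>g^{3/4}\big]\leq e^{-g^{3/2}/2},\qquad\mathbb P\big[\|B_x\|_\HS<g/2\big]\leq e^{-cg^2}.$$
The torus $A$ has a $\frac1g$-net with at most $g^{Cg}$ points. We can thus choose $f$ for which neither event occurs on this net. By Bertini's theorem, we can also assume that $f$ vanishes transversally.

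Let $M=\max_x|W_xf(0)|$, so that $|W_xf(z)|\leq Me^{|z|^2/2}$. By Cauchy's estimates on complex lines and polarization, the derivatives of $W_xf$ of order at most $3$ have multilinear norms at most $CM$ on the unit ball. Since $W_{x+a}f$ equals $W_aW_xf$ up to a phase, the functions $|W_xf(0)|$ and $\|B_x\|_\HS$ are Lipschitz in $x$, with constants $CM$ and $CM\sqrt g$. It follows that $M\leq2g^{3/4}$, and that for all $x$,
$$\|B_x\|_\op\leq Cg^{3/4},\qquad\|B_x\|_\HS\geq g/3.$$
At a zero $x$ of $f$, the form $q_x$ is a non-zero multiple of the restriction of $B_x$ to a hyperplane. This restriction lowers $\|B_x\|^2_\HS$ by at most $2\|B_x\|_\op^2$. Hence $q_x\neq0$ and $\|q_x\|_\op\leq Cg^{-1/4}\|q_x\|_\HS$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{theorem1}]
Assume first that $d<n$. For $[x]\in Z(s)$, the polynomials $s_1(x,\cdot),\dots,s_d(x,\cdot)$ have a common zero on the unit sphere of $x^\perp$. Thus $Z(s)$ contains a line. Let $h$ be any Hermitian metric, and choose a pair $(x,v)$ which maximizes $u$ among the pairs spanning this line. There $\Delta u\leq0$, and Lemma~\ref{pointwise} gives $\hc_h(v)u\geq2$.

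Assume now~\eqref{range}. The map $(s,x,v)\mapsto J(x,v)$ is a submersion. By Sard's theorem, $0$ is almost surely a regular value of $J$. We fix such an $s$, which vanishes transversally and belongs to all the typical events of Section~\ref{jets}. None of these conditions involves a metric. Let $h$ be any Hermitian metric on $Z(s)$, and $u$ the associated function.

Let $\widehat Z$ be the set of unit vectors $x$ with $s(x)=0$. For $x\in\widehat Z$, the linear form $s_1(x,\cdot)$ on $x^\perp$ is non-zero. Its kernel is $T_{[x]}Z(s)=\{x,\nu\}^\perp$ for some unit vector $\nu\perp x$. By the coarea formula, the measure $\lim_{a\to\infty}\delta_a(s_0)\delta_a(s_1)\vol$ has the form $\mathrm d\lambda(x)\dd v$. Here $\lambda$ is a non-zero finite positive measure on $\widehat Z$, and $\mathrm dv$ is uniform on the unit sphere of $\{x,\nu\}^\perp$. For any smooth $f$, the function $z\mapsto D_f(0,0,z)$ is the density near $0$ of the image of $f\dd\lambda\dd v$ under $(s_2,\dots,s_k)$.

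On $\{x,\nu\}^\perp$, write $u(x,v)=\sum_ih_i(x)|\langle v,e_i\rangle|^2$, with $h_i(x)>0$ and $(e_i)$ orthonormal. Let $\theta_i=(x,\nu,e_i)$. On $\mathcal E$ we have $d^4w_3=|s_{k+1}|^2w_2$. Hence, for $z$ near $0$,
$$D_u(0,0,z)=\int_{\widehat Z}\sum_ih_i\,\rho_{\theta_i,2}(z)\dd\lambda,\qquad D_{|s_{k+1}|^2u}(0,0,z)=\int_{\widehat Z}\sum_ih_i\,d^4\rho_{\theta_i,3}(z)\dd\lambda.$$
The sums do not depend on the choice of $(e_i)$. By Lemma~\ref{fourier}, they are continuous in $x$, and we may differentiate twice in $z$ under the integrals.

Lemma~\ref{lower} gives $D_u(0)>0$. By Propositions~\ref{formula1} and~\ref{cancel},
$$|D_{\Delta u}(0)|\leq(k+1)(d-k)\,d^{-3}D_u(0)\leq\frac1dD_u(0).$$
So $\Delta u-u/d$ has non-positive integral against a non-zero positive measure carried by $J^{-1}(0)$. Hence there is a point of $J^{-1}(0)$ where $\Delta u\leq u/d$. At this point, Lemma~\ref{pointwise} gives $\hc_h(v)|v|_h^2\geq2-1/d$. Since $h$ was arbitrary, $K(Z(s))\geq2-1/d$.
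\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem2}]
Fix a large multiple $g$ of $4$, and let $A$, $L$ and $f$ be as in Proposition~\ref{goodtheta}. For $d\geq1$, let $\mathcal U_d\subset H^0(A,L^d)$ be the set of sections which vanish transversally and whose zero locus satisfies $\|q_x\|_\op<\epsilon_0\|q_x\|_\HS$ everywhere. This set is open.

Let us show that $\mathcal U_d$ is not empty, using four squares as in Zarhin's trick. By Lagrange's theorem, $d$ is the squared norm of a quaternion with integer coordinates. Multiplication by this quaternion on $(\Z^4)^{g/4}$ is an integer matrix $T$ with $T^{\mathsf T}T=d\,\Id$. Then $T\Gamma\subset\Gamma$, and
$$\forall\gamma\in\Gamma,\quad f(T(z+\gamma))=f(Tz)\,e^{d(\langle z,\gamma\rangle+|\gamma|^2/2)}.$$
So $f\circ T$ is a section of $L^d$. Since $T$ is a similarity of $\C^g$, it preserves the ratio of the two norms of the second fundamental form. Hence $f\circ T\in\mathcal U_d$.

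Let $Y$ be the zero locus of an element of $\mathcal U_d$, and assume that $Y$ has a K\"ahler metric $h$ with $\hc_h<0$. By~\eqref{Hpos}, at each $x\in Y$, Proposition~\ref{trace} applies to $H_x-\epsilon\|\cdot\|^2$ for some $\epsilon>0$. Thus $\tr(H_{x|q_x^\perp})>0$ at every point, which contradicts Proposition~\ref{formula2}. So $Y$ has no such metric.

Finally, a line bundle of degree at least $3$ on an elliptic curve is very ample and projectively normal. By the K\"unneth formula, the same holds for $L$. Let $n_0=\dim H^0(A,L)-1$. For $n\geq n_0$, we get an embedding $A\subset\CP^{n_0}\subset\CP^n$ for which the restriction
$$H^0(\CP^n,\mathcal O(d))\to H^0(A,L^d)$$
is onto for every $d\geq1$. The polynomials $s$ which restrict to an element of $\mathcal U_d$ and vanish transversally on $\CP^n$ therefore form a non-empty open set. For such an $s$, a K\"ahler metric on $Z(s)$ with $\hc<0$ would restrict to a K\"ahler metric with $\hc<0$ on $Y=Z(s)\cap A$. We have just seen that this is impossible.
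\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
By~\cite{BK}, for $d\geq P(n)$ the hypersurface $Z(s)$ is almost surely hyperbolic. Together with Theorem~\ref{theorem1}, this proves (1). It also shows that the open set of Theorem~\ref{theorem2} contains a hyperbolic hypersurface. Hyperbolicity is an open condition in smooth families of compact manifolds~\cite{brody}, which gives (2).
\end{proof}

\end{document}
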